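\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[subsection]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{quest}[theo]{Question}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{exem}[theo]{Example}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\DB}{\mathrm{D^b}}
\newcommand{\vol}{\mathrm{vol}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}

\title{\sc Exceptional objects on projective spaces are determined by their Chern characters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
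Let $E$ be an exceptional object in the derived category of the complex projective space $\PP^n$. We prove, for all $n$, that $E$ is determined up to shift by its Chern character. The rank of $E$ is never zero, and up to shifts and twists by line bundles there are finitely many exceptional objects of each rank. We also show that an exceptional bundle obtained from line bundles by mutations is determined, among such bundles, by its slope.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\DB(\PP^n)$ be the bounded derived category of coherent sheaves on $\PP^n$ over $\mathbb C$. An object $E$ is \emph{exceptional} if $\Hom(E,E)=\mathbb C$ and $\Ext^p(E,E)=0$ for $p\neq0$. Such an object has no deformations, so one expects discrete invariants to determine it. On the plane, the work of Dr\'ezet--Le Potier \cite{DLP}, Gorodentsev--Rudakov \cite{GR} and Kuleshov--Orlov \cite{KO} gives the following.

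\begin{theo}
Every exceptional object of $\DB(\PP^2)$ is a shift of a stable vector bundle, and this bundle is determined by its slope $\mu=c_1/\rk$.
\end{theo}

A basic problem in the theory of helices (see \cite{Rud} for that theory) is to extend this uniqueness to higher dimension.

\begin{quest}\label{question}
Is an exceptional bundle on $\PP^n$ determined by its Chern character? Does the same hold, up to shift, for exceptional objects?
\end{quest}

On $\PP^3$ one can restrict to a quartic K3 surface. This yields the stability of exceptional bundles and a positive answer for bundles, see Zube \cite{Zub} and Polishchuk \cite{Pol2}. In arbitrary dimension, Coskun, Huizenga and Smith \cite{CHS} proved that exceptional Steiner bundles are stable. Polishchuk \cite{Pol1} proved that if $n+1$ is a power of a prime $p$, then the rank of an exceptional object is $\pm1$ modulo $p$, and in particular is not zero.

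The classical argument starts from the equality $\chi(E,F)=1$, which holds for two exceptional bundles with the same Chern character. On a surface it produces a morphism, and stability turns this morphism into an isomorphism. In higher dimension the intermediate Ext groups may account for the Euler characteristic, so the argument fails even for stable bundles. We answer Question \ref{question} in every dimension by a different method.

\begin{theo}[Main Theorem]\label{main}
Let $E$ and $F$ be exceptional objects of $\DB(\PP^n)$. If
\[
\chi(E,F)=\chi(F,E),
\]
then $F$ is isomorphic to a shift of $E$. In particular this holds if $\ch(E)$ and $\ch(F)$ are proportional.
\end{theo}

The proof also gives a boundedness statement.

\begin{theo}\label{bounded}
An exceptional object of $\DB(\PP^n)$ has non-zero rank. For every $r\geq1$, there are at most $(6r+1)^{n+1}$ exceptional objects of rank $\pm r$, up to shifts and twists by line bundles.
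\end{theo}

An exceptional object is \emph{constructible} if, up to shift, it belongs to a collection obtained from $(\OO,\ldots,\OO(n))$ by mutations. Constructible objects are shifts of vector bundles \cite{GR,BP}. For them we recover the full uniqueness statement of Dr\'ezet and Le Potier.

\begin{theo}\label{slope}
Two constructible exceptional bundles on $\PP^n$ with the same slope are isomorphic.
\end{theo}

Theorems \ref{main} and \ref{bounded} do not assume that the objects are constructible, or sheaves, or members of a full exceptional collection. Their proof has two parts. We first view an exceptional object as a spherical object in a Calabi--Yau category and simplify it by the twists of Seidel and Thomas \cite{ST}. This general strategy was used in other settings by Ishii--Uehara \cite{IU} and Bapat--Deopurkar--Licata \cite{BDL}. Our measure of complexity is the highest weight for a subgroup $\mathrm{SL}_2$. Its definition rests on the equivariance of exceptional objects, which was exploited in \cite{Pol1}.

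We then show that the sequence of twists can be read off from the Chern character. This is a ping-pong argument for a hypergeometric group. Brav and Thomas \cite{BT} used ping-pong in rank four, and their examples include the groups which occur here for $n=3,4$. We play with different sets, defined by binomial sums for all $n$.

Section 2 contains the numerical part of the argument. Section 3 contains the categorical part and the proof of the main theorem. Theorems \ref{bounded} and \ref{slope} are proved in Section 4.

\section{Positivity in the Grothendieck group}

The exceptional objects on $\PP^1$ are the shifted line bundles, so we assume $n\geq2$. We put $N=n+1$ and
\[
\langle u,v\rangle=\chi(u,v)-\chi(v,u),\qquad u,v\in K_0(\PP^n).
\]

\subsection{Coordinates and binomial sums}

Write $\PP^n=\PP(V)$ with $\dim V=N$. By Beilinson \cite{Bei}, the bundles $\Omega^{n-i}(n-i)$, for $0\leq i\leq n$, form a full strong exceptional collection. The space of morphisms from the $i$-th to the $j$-th is $\Lambda^{j-i}V$, and composition is the exterior product.

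Let $e_0,\ldots,e_n$ be the classes of these bundles, and write a class as $v=\sum_{i=0}^nx_ie_i$. We extend both sequences to all $i\in\ZZ$ by the rules
\[
e_{i+N}=-e_i,\qquad x_{i+N}=-x_i.
\]
An \textbf{interval} will always mean a set $[a,b]\subset\ZZ$ with $a<b$. To each interval we attach the linear form
\[
\pi_{[a,b]}(v)=\sum_{k=0}^{b-a}\binom{b-a}{k}x_{a+k}.
\]
For $b-a\geq2$, Pascal's rule gives $\pi_{[a,b]}=\pi_{[a,b-1]}+\pi_{[a+1,b]}$. Evaluating on the basis, we find
\begin{equation}\label{forms}
\langle e_i,v\rangle=\pi_{[i,i+N]}(v),\qquad \rk(v)=\pi_{[0,n]}(v),\qquad c_1(v)=-\pi_{[0,n-1]}(v).
\end{equation}
The transvection
\[
t_i(v)=v-\langle e_i,v\rangle e_i
\]
preserves $\langle\ ,\ \rangle$ and depends only on $i$ modulo $N$.

\begin{defi}\label{cone}
Fix $j\in\ZZ$. For a class $v$ and integers $\alpha,\beta\geq0$, not both zero, put $p(\alpha,\beta)=\pi_{[j-\alpha,j+\beta]}(v)$. We denote by $X_j$ the set of classes $v$ such that:
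\begin{enumerate}
\item $p(\alpha,0)>0$ and $p(0,\beta)>0$ for $1\leq\alpha,\beta\leq n$,
\item $|\pi_I(v)|\leq\min\{p(1,0),p(0,1)\}$ for every interval $I$ disjoint from $j+N\ZZ$.
\end{enumerate}
\end{defi}

Note that $X_{j+N}=-X_j$. For $\alpha,\beta\geq1$ we have
\begin{equation}\label{pascal}
p(\alpha,\beta)=p(\alpha-1,\beta)+p(\alpha,\beta-1).
\end{equation}
Hence, for $v\in X_j$ and $\alpha,\beta\leq n$, the numbers $p(\alpha,\beta)$ are positive. They increase strictly with $\alpha$ when $\beta\geq1$, and with $\beta$ when $\alpha\geq1$.

\begin{exem}
The class $e_j$ lies in $X_j$, since the numbers in item 1 equal $1$ and the sums $\pi_I$ in item 2 vanish. The class of $T_{\PP^n}(-1)$ is $Ne_n+e_{n+1}$, and it lies in $X_n$.
\end{exem}

\subsection{Ping-pong for the skew-symmetric Euler form}

\begin{prop}\label{pingpong}
Let $v\in\pm X_j$ and $l\not\equiv j\pmod N$. Then $y=|\langle e_l,v\rangle|$ is not zero, and $t_l^m(v)\in\pm X_l$ for every integer $m\neq0$. Moreover, for $1\leq b\leq n$, the absolute values of $\pi_{[l,l+b]}$ and $\pi_{[l-b,l]}$ on $t_l^m(v)$ lie between $(|m|-1)y$ and $(|m|+1)y$.
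\end{prop}

\begin{proof}
After translating the indices and changing the sign of $v$, we may assume that $l=0$, $1\leq j\leq n$ and $v\in X_j$. Then
\[
y=\langle e_0,v\rangle=p(j,N-j)\geq p(1,1)=p(1,0)+p(0,1)>0.
\]
We claim that
\begin{align}
|\pi_{[0,b]}(v)|&<y &&\text{for }1\leq b\leq n,\label{est1}\\
|\pi_I(v)|+|\pi_{[0,1]}(v)|&\leq y &&\text{for every interval }I\subset[1,n].\label{est2}
\end{align}
If $b<j$, then \eqref{est1} follows from item 2 of Definition \ref{cone}. If $b\geq j$, it follows from $0<p(j,b-j)<p(j,N-j)$.

For \eqref{est2}, observe that $|\pi_{[0,1]}(v)|$ is always at most $p(1,0)$, and is also at most $p(0,1)$ if $j\geq2$. If $j\notin I$, then $|\pi_I(v)|\leq p(0,1)$ and we are done. Otherwise $I=[j-\alpha,j+\beta]$ with $\alpha<j$ and $\beta<N-j$. We apply \eqref{pascal} in three cases.
\begin{itemize}
\item If $\alpha=0$, then $y\geq p(1,\beta)\geq p(0,\beta)+p(1,0)$.
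\item If $\beta=0$, then $j\geq2$ and $y\geq p(\alpha,1)\geq p(\alpha,0)+p(0,1)$.
\item If $\alpha,\beta\geq1$, then $y\geq p(\alpha,\beta+1)+p(\alpha+1,\beta)\geq p(\alpha,\beta)+p(1,1)$.
\end{itemize}
This proves the claim. By the symmetry $i\mapsto N-i$, the same inequalities hold with $[N-b,N]$ in place of $[0,b]$ and $[n,N]$ in place of $[0,1]$.

Let $\epsilon$ be the sign of $m$, and put $v'=-\epsilon\,t_0^m(v)=|m|ye_0-\epsilon v$. For $1\leq b\leq n$ we have
\[
\pi_{[0,b]}(v')=|m|y-\epsilon\pi_{[0,b]}(v),\qquad
\pi_{[-b,0]}(v')=|m|y+\epsilon\pi_{[N-b,N]}(v).
\]
By \eqref{est1}, these numbers are positive and lie in the stated range. For $I\subset[1,n]$ we have $|\pi_I(v')|=|\pi_I(v)|$. By \eqref{est2}, this is bounded by both $\pi_{[0,1]}(v')$ and $\pi_{[-1,0]}(v')$. Thus $v'\in X_0$.
\end{proof}

\begin{defi}
A \textbf{reduced expression} of a class $v$ is an equality
\[
v=\pm\,t_{i_k}^{m_k}\cdots t_{i_1}^{m_1}(e_{i_0}),\qquad k\geq0,
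\]
where the indices lie in $\{0,\ldots,n\}$, consecutive indices are distinct, and the exponents are non-zero. Its \textbf{leading index} is $i_k$. Its \textbf{leading exponent} is $m_k$, with the convention $m_0=0$.
\end{defi}

Since $t_i(e_i)=e_i$, every class obtained from some $\pm e_i$ by the $t_l^{\pm1}$ has a reduced expression.

\begin{cor}\label{free}
A class $v$ with a reduced expression as above lies in $\pm X_{i_k}$. If $\langle e_l,v\rangle=0$ for some $l$, then $k=0$ and $l\equiv i_0\pmod N$.
\end{cor}

\begin{proof}
The first assertion follows from Proposition \ref{pingpong} by induction on $k$. The same proposition then gives $\langle e_l,v\rangle\neq0$ for $l\not\equiv i_k$. If $k\geq1$, then $\langle e_{i_k},v\rangle=\langle e_{i_k},t_{i_k}^{-m_k}v\rangle$. This is non-zero because $t_{i_k}^{-m_k}v\in\pm X_{i_{k-1}}$.
\end{proof}

\section{Exceptional objects and spherical twists}

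\subsection{Twisted complexes over the exterior algebra}

We place $V$ in cohomological degree $1$ and use the Koszul sign rule. We fix a generator $\vol$ of $\Lambda^NV$.

\begin{defi}
A \textbf{twisted complex} is a pair $F=(M,\delta)$. Here $M=\bigoplus_{i\in\ZZ}M_i$ is finite-dimensional, each $M_i$ is a graded vector space, and
\[
\delta\in\bigoplus_{i,k}\Hom(M_i,M_{i+k})\otimes\Lambda^kV
\]
has total degree $1$ and square zero. We call $i$ the \textbf{position} of $M_i$, to distinguish it from the cohomological degree. We say that $F$ is \textbf{minimal} if the component $\delta_0$ with $k=0$ vanishes.
\end{defi}

For two twisted complexes we set
\[
\hom_l(F,F')=\bigoplus_{i,k}\Hom(M_i,M'_{i+k+lN})\otimes\Lambda^kV,\qquad
\hom(F,F')=\bigoplus_{l\in\ZZ}\hom_l(F,F'),
\]
with differential $\varphi\mapsto\delta'\varphi-(-1)^{|\varphi|}\varphi\delta$. Two twisted complexes are \emph{equivalent} if they are homotopy equivalent through elements of $\hom_0$. By homological perturbation, $F$ is equivalent to a minimal twisted complex with underlying space $H^*(M,\delta_0)$. This space, with its degrees and positions, is invariant under equivalence.

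Taking the supertrace of the coefficient of $\vol$ in a composite gives perfect pairings of complexes
\begin{equation}\label{CY}
\hom_l(F,F')\otimes\hom_{-1-l}(F',F)\longrightarrow\mathbb C[-N].
\end{equation}

Let $S_i$ be the one-dimensional twisted complex in position $i$ and degree $0$. By Beilinson's theorem, $\DB(\PP^n)$ is equivalent to the category of twisted complexes with positions in $\{0,\ldots,n\}$ and morphisms $H^0\hom_0$. Under this equivalence $S_i$ corresponds to $\Omega^{n-i}(n-i)[-i]$. Thus the formula
\[
[F]=\sum_{i\in\ZZ}(-1)^i\chi(M_i)\,e_i\ \in K_0(\PP^n)
\]
extends the usual class to all twisted complexes. It is invariant under equivalence.

If positions are read modulo $N$, the twisted complexes with the complexes $\hom$ form a pretriangulated dg category. The $S_i$ generate in it the usual model for complexes on $[V/\mu_N]$ supported at the origin (compare \cite{Bri}). We have $\hom(S_i,S_i)=\mathbb C\oplus\mathbb C\,\vol$, so by \eqref{CY} the object $S_i$ is spherical in the sense of \cite{ST}. By \cite[Proposition 2.10]{ST}, the dg functors
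\begin{align*}
T_iF&=\Cone\Big(\bigoplus_{s\equiv i}\hom_0(S_s,F)\otimes S_s\longrightarrow F\Big),\\
T_i^{-1}F&=\Cone\Big(F\longrightarrow\bigoplus_{s\equiv i}\hom_0(F,S_s)^*\otimes S_s\Big)[-1]
\end{align*}
are mutually inverse up to homotopy. Here the congruences are modulo $N$. The maps involved are built from evaluations and coevaluations, which lie in $\hom_0$. So $T_iT_i^{-1}F$ and $T_i^{-1}T_iF$ are equivalent to $F$ in our sense.

The twists commute with shifts and with the translation of all positions by $N$. Directly from the definitions and \eqref{forms}, we get
\begin{equation}\label{twistclass}
T_iS_i\simeq S_{i-N}[1-N],\qquad [T_iF]=t_i[F].
\end{equation}

\subsection{Proof of the main theorem}

The categorical input is the following statement.

\begin{prop}\label{key}
Let $E$ be an exceptional object of $\DB(\PP^n)$. As a twisted complex, $E$ is equivalent to a shift of $g(S_i)$, for some $i\in\ZZ$ and some word $g$ in $T_0^{\pm1},\ldots,T_n^{\pm1}$.
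\end{prop}

Its proof occupies the next two subsections. Let us first deduce Theorem \ref{main} from it.

Up to shifts, write $E\simeq g(S_i)$ and $F\simeq g'(S_l)$. In the free group on $T_0,\ldots,T_n$, write $g'^{-1}g=uT_i^m$, where $u$ is a reduced word which does not end with $T_i^{\pm1}$. Let $\bar u$ be the corresponding product of transvections, so that $\bar u(e_i)$ is a reduced expression. By \eqref{twistclass},
\[
\langle[F],[E]\rangle=\pm\langle e_l,\bar u(e_i)\rangle.
\]
Suppose that this number vanishes. Corollary \ref{free} shows that $u$ is empty and that $l\equiv i\pmod N$. Then $E\simeq g'(S_{i-mN})$ up to shift. So $E$ and $F$ agree up to a shift and a translation of positions by a multiple of $N$. Both have non-zero minimal models with positions in $\{0,\ldots,n\}$, hence the translation is trivial. Therefore $F$ is a shift of $E$ in $\DB(\PP^n)$. \qed

\subsection{Some lemmas on weights}

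Choose a decomposition $V=U\oplus W$ with $\dim U=2$, and let $G=\mathrm{SL}(U)$. Let $\xi,\eta$ be a basis of $U$. Weights are taken with respect to the diagonal torus, so that $\xi$, $\eta$ and $W$ have weights $1$, $-1$ and $0$. The weights of $\Lambda V$ are $-1$, $0$ and $1$, and its part of weight $1$ is $\xi\wedge\Lambda W$.

A twisted complex is \emph{equivariant} if $G$ acts on $M$, preserving degrees and positions, and $\delta$ is invariant. We call it \textbf{$G$-spherical} if moreover $H^*\hom(F,F)$ is a two-dimensional trivial representation.

The twists $T_i^{\pm1}$ preserve $G$-spherical complexes, because they induce $G$-linear quasi-isomorphisms on the complexes $\hom$. Since $G$ is reductive, minimal models can be formed equivariantly.

\begin{lem}\label{equiv}
An exceptional object of $\DB(\PP^n)$ is represented by a minimal $G$-spherical twisted complex.
\end{lem}

\begin{proof}
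Equivariance of exceptional objects is known (see \cite{Pol1}); we give the argument in the form needed here. Represent the object by a minimal $F=(M,\delta)$ with positions in $\{0,\ldots,n\}$. Let $A$ be the algebraic group of invertible elements of degree zero in the algebra $\hom_0(F,F)$, where the differential is ignored. The group $G$ acts on $A$ through $V$, and $A\rtimes G$ acts on the scheme of all differentials on $M$.

At a differential with $\Ext^1=0$, the tangent space of this scheme equals that of the $A$-orbit, so the $A$-orbit is open. This applies to every point of the connected set $G\delta$, which therefore lies in one $A$-orbit. Hence the stabilizer of $\delta$ in $A\rtimes G$ surjects onto $G$. As $G$ is semisimple and simply connected, this surjection has a section.

Let $A_0\subset A$ be the group of automorphisms of $M$ preserving degrees and positions. Then $A_0\times G$ is a Levi subgroup of $A\rtimes G$. After conjugation by an element of the unipotent radical of $A$, the section takes values in $A_0\times G$. The conjugate differential is still minimal, and it is invariant for an action of $G$ on $M$.

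Finally, the restriction on positions gives $\hom(F,F)=\hom_0\oplus\hom_{-1}$. The first summand has one-dimensional cohomology, and the second is dual to it by \eqref{CY}. The group $G$ acts trivially on both cohomology lines.
\end{proof}

Let now $F=(M,\delta)$ be minimal and $G$-spherical. We write $M^{(s)}$ for the weight spaces of $M$. Let $w\geq0$ be the largest weight and put $H=M^{(w)}$. Let $a\in\End(M)\otimes\Lambda W$ be the image of $\delta$ under the projection $\Lambda V\to\Lambda W$. It has square zero and commutes with $G$.

\begin{lem}\label{top}
The element $a$ vanishes on $M^{(w)}$ and $M^{(-w)}$, and all positions occurring in these two spaces are congruent modulo $N$. If $w=0$, then $F$ is a shift of some $S_i$.
\end{lem}

\begin{proof}
A Weyl element of $G$ identifies $M^{(-w)}$ with $H$, compatibly with $a$, degrees and positions. The part of weight $2w+1$ of $\hom(F,F)$ is therefore
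\begin{equation}\label{topweight}
\bigoplus_{i'-i\equiv k+1}\Hom(H_i,H_{i'})\otimes(\xi\wedge\Lambda^kW).
\end{equation}
Its differential is, up to sign, the commutator with $a$. Indeed, the terms of $\delta$ containing $\xi$ act by zero because $\xi\wedge\xi=0$. The remaining terms containing $\eta$ would require a weight $\pm(w+1)$ in $M$. Since $2w+1\neq0$, the complex \eqref{topweight} is acyclic.

Suppose that $a|_H\neq0$, and let $k\geq1$ be the least exterior degree occurring in it. For $z\in W^*$, contraction with $z$ is an odd derivation $\iota_z$. Applying it to $a^2=0$, we see that $\xi\cdot\iota_z(a|_H)$ is a cocycle in \eqref{topweight}. For suitable $z$ it has a non-zero component in $\xi\wedge\Lambda^{k-1}W$. But every coboundary has all its components in $\xi\wedge\Lambda^{\geq k}W$, a contradiction.

Thus $a|_H=0$. The complex \eqref{topweight} is acyclic and has zero differential, so it is zero. As $\dim W=N-2$, every non-zero residue modulo $N$ is of the form $k+1$ with $\Lambda^kW\neq0$. This proves the assertion on positions.

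If $w=0$, then $M=H$, so $\delta=d\otimes\vol$ with $d\in\End(M)$ of degree $1-N$. The dimension of $H^*\hom(F,F)$ is twice that of the kernel of $[d,-]$ on $\End(M)$. So this kernel is spanned by the identity. It contains the component of lowest degree of $\End(M)$, since $d$ has negative degree. This forces $M$ to be concentrated in one degree, and then $\dim M=1$.
\end{proof}

\subsection{The descent}

We now prove Proposition \ref{key}. By Lemmas \ref{equiv} and \ref{top}, it follows by induction from the next statement.

\begin{prop}
Let $F$ be minimal and $G$-spherical, with $w\geq1$, and let $i$ be a position of $H$. Then the pair $(w,\dim H)$ is lexicographically smaller for the minimal model of $T_iF$ or for that of $T_i^{-1}F$.
\end{prop}

\begin{proof}
In this proof positions are read modulo $N$, and we may assume that $i=0$. Put $h=\dim H$ and $H'=(M^{(-w)})^*$. We filter each complex $\hom$ by exterior degree in three steps: degree $0$, degrees $1$ to $N-1$, and degree $N$.

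\medskip\noindent\fbox{\textbf{Step 1}} \emph{The complexes $K=\hom(S_0,F)$ and $K'=\hom(F,S_0)$.}

We have $K=\bigoplus_{k=0}^NM_k\otimes\Lambda^kV$. Since $H$ lies in position $0$, it occurs in $K$ only multiplied by $1$ or $\vol$. Thus $K$ has no weight larger than $w$. The graded pieces of its part of weight $w$ are
\[
H,\qquad C=\bigoplus_{k=0}^{N-2}M^{(w-1)}_{k+1}\otimes(\xi\wedge\Lambda^kW),\qquad H\otimes\vol.
\]
The outer pieces have zero differential. Let $\overline C$ be the cohomology of $C$. The first page of the spectral sequence is a complex
\[
H\xrightarrow{\ \beta\ }\overline C\xrightarrow{\ \gamma\ }H\otimes\vol.
\]
Put $\nu=\dim\overline C$, $b=\rk\beta$ and $c=\rk\gamma$. Then $b+c\leq\nu$.

Similarly, $K'$ has no weight larger than $w$. Its part of weight $w$ has graded pieces $H'$, $C'$ and $H'\otimes\vol$, where $C'$ is built from $(M^{(1-w)})^*$ and $\xi\wedge\Lambda W$. It gives a complex
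\[
H'\xrightarrow{\ \beta'\ }\overline{C'}\xrightarrow{\ \gamma'\ }H'\otimes\vol.
\]
By \eqref{CY}, the part of weight $w$ of $K'$ is dual to the part of weight $-w$ of $K$, with the filtration reversed. The Weyl element identifies the latter with the part of weight $w$ of $K$. Hence
\[
\dim\overline{C'}=\nu,\qquad\rk\beta'=c,\qquad\rk\gamma'=b.
\]

\medskip\noindent\fbox{\textbf{Step 2}} \emph{We have $\nu>0$, and either $b=\nu$ or $c=\nu$.}

Consider the part of weight $2w$ of $\hom(F,F)$, which is acyclic because $w\geq1$. The part of weight $2w$ of $\End(M)$ is $H\otimes H'$. By Lemma \ref{top}, it can be multiplied only by $1$ or $\vol$. The part of weight $2w-1$ of $\End(M)$ is
\[
\Hom(M^{(-w)},M^{(w-1)})\oplus\Hom(M^{(1-w)},M^{(w)}),
\]
and it is multiplied by $\xi\wedge\Lambda W$. The graded pieces are therefore
\[
H\otimes H',\qquad (C\otimes H')\oplus(H\otimes C'),\qquad H\otimes H'\otimes\vol.
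\]
Since $a$ vanishes on $M^{(\pm w)}$, the differential of the middle piece is induced by those of $C$ and $C'$. So the first page of the spectral sequence is
\[
H\otimes H'\longrightarrow(\overline C\otimes H')\oplus(H\otimes\overline{C'})\longrightarrow H\otimes H'\otimes\vol.
\]
Left and right multiplication by $\delta$ show that, up to signs, the first map is $(\beta\otimes1,1\otimes\beta')$ and the second is $(\gamma\otimes1,1\otimes\gamma')$.

The kernel of the first map is $\ker\beta\otimes\ker\beta'$. The cokernel of the second is $\operatorname{coker}\gamma\otimes\operatorname{coker}\gamma'$. Both have dimension $(h-b)(h-c)$. The middle cohomology thus has dimension
\[
2h\nu-2\big(h^2-(h-b)(h-c)\big)=2h(\nu-b-c)+2bc.
\]
No later differential meets the middle term, so this number is zero. Hence $\nu=b+c$ and $bc=0$.

If $\nu=0$, acyclicity forces the remaining differential $H\otimes H'\to H\otimes H'\otimes\vol$ to be bijective. This would be an automorphism of degree $1-N\neq0$ of a non-zero finite-dimensional graded space, which is impossible.

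\medskip\noindent\fbox{\textbf{Step 3}} \emph{The effect of the twists.}

The twists $T_0^{\pm1}$ do not change the spaces $M_s$ for $s\neq0$, and these have only weights smaller than $w$.

In position $0$, the minimal model of $T_0F$ is the cohomology of the cone of the projection $K\to M_0$. Up to shift, this is the cohomology of the subcomplex of $K$ of positive exterior degree. It has no weight larger than $w$, and its part of weight $w$ has dimension
\[
\nu+h-2\rk\gamma=h+\nu-2c.
\]
Likewise, the minimal model of $T_0^{-1}F$ in position $0$ is dual, up to shift, to the cohomology of the subcomplex of $K'$ of positive exterior degree. A representation of $G$ and its dual have the same weights. So there is no weight larger than $w$, and the part of weight $w$ has dimension $h+\nu-2b$.

By Step 2, one of these two dimensions equals $h-\nu<h$. This proves the proposition.
\end{proof}

\section{Conclusion: boundedness and slopes}

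\subsection{Exceptional objects of given rank}

\begin{proof}[Proof of Theorem \ref{bounded}]
Let $E$ be exceptional. By Proposition \ref{key} and \eqref{twistclass}, the class $v=[E]$ has a reduced expression. Let $j$ be its leading index. After a shift we have $v\in X_j$, so
\[
r=\rk E=p(j,n-j)>0.
\]
The formulas \eqref{forms} and Pascal's rule give
\[
\mu(E)=-\frac{\pi_{[0,n-1]}(v)}{r}=-1+\frac{\pi_{[1,n]}(v)}{r}.
\]
Thus $\mu(E)<0$ if $j\neq n$, and $\mu(E)>-1$ if $j\neq0$.

We next describe the twist by $\OO(1)$. Bott's formula gives $x_i=(-1)^{n-i}\chi(E(i-n))$ for $0\leq i\leq n$. The $N$-th difference of the Hilbert polynomial vanishes, so
\[
[E(1)]=-D\,t_0^{-1}[E],\qquad\text{where }D(e_i)=e_{i-1}.
\]
Since $Dt_iD^{-1}=t_{i-1}$, this rule and its inverse produce a reduced expression of each $[E(k)]$ from that of $[E]$. By the slope inequalities, the leading index is $0$ for $k\ll0$ and $n$ for $k\gg0$.

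Choose $k$ such that the leading index is $0$ for $E(k)$ and is not $0$ for $E(k+1)$. Suppose that it equals $n$ for $E(k+1)$. Then $t_0^{-1}[E(k)]$ still has leading index $0$. So either $[E(k)]=\pm e_0$, or the leading exponents of $E(k)$ and $E(k+1)$ are two consecutive non-zero integers. After twisting and shifting $E$, we may therefore assume that $v\in X_j$ and that one of the following holds.
\begin{itemize}
\item We have $0<j<n$. Then $r\geq p(1,0)+p(0,1)$.
\item We have $v=e_0$. Then $r=p(1,0)=p(0,1)=1$.
\item We have $j\in\{0,n\}$, and the leading exponent $m$ satisfies $|m|\geq2$. Then $r$ is $p(0,n)$ or $p(n,0)$. Proposition \ref{pingpong} bounds $p(1,0)$ and $p(0,1)$ by $\frac{|m|+1}{|m|-1}r\leq3r$.
\end{itemize}
In all cases, Definition \ref{cone} gives $|x_i+x_{i+1}|\leq3r$ for $0\leq i\leq n$. By \eqref{forms} and Pascal's rule, these $N$ integers determine the linear form $\langle-,v\rangle$. If the class $v'$ of another exceptional object gives the same integers, then $\langle v,v'\rangle=\langle v,v\rangle=0$. By Theorem \ref{main}, the two objects agree up to shift. This gives the bound $(6r+1)^N$.
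\end{proof}

\subsection{Slopes of constructible bundles}

The braid group on $N$ strands acts by mutations on full exceptional collections, considered up to shifts of their members \cite{GR,BP}. On the exceptional bases $(v_0,\ldots,v_n)$ of $K_0(\PP^n)$, we let the generator $\sigma_{i+1}$ act by
\[
(v_i,v_{i+1})\longmapsto\big(\chi(v_i,v_{i+1})v_i-v_{i+1},\ v_i\big).
\]
This agrees with the action on objects up to the signs of the classes, and signs do not affect slopes.

We extend an exceptional basis to all indices by $v_{i+N}=v_i\otimes\OO(N)$. By Serre duality, any $N$ consecutive terms form an exceptional basis. For $1\leq k\leq N$, put
\[
[u_1,\ldots,u_k]=\det\big(\ch_{s-1}(u_t)\big)_{1\leq s,t\leq k}\in\mathbb Q.
\]
These brackets are unchanged when all the $u_t$ are tensored by one line bundle. We call the basis \textbf{positive} if $[v_i,\ldots,v_{i+k-1}]>0$ for all $i\in\ZZ$ and $1\leq k\leq N$. The cases $k=1,2$ say that the ranks are positive and that the slopes increase strictly.

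\begin{prop}\label{positive}
Every basis obtained from $([\OO],\ldots,[\OO(n)])$ by mutations is positive.
\end{prop}

\begin{proof}
For the initial basis, the brackets are positive multiples of Vandermonde determinants. Dualizing and reversing the order preserves positivity and exchanges left and right mutations. So it suffices to treat $\sigma_{i+1}$, applied to a positive basis. Put $v'=\chi(v_i,v_{i+1})v_i-v_{i+1}$. Since $v'\wedge v_i=v_i\wedge v_{i+1}$, a bracket containing both terms of the mutated pair is unchanged.

For any exceptional basis, the form $\chi(-,v_s)$ vanishes on $v_{s+1},\ldots,v_{s+n}$. It takes the value $1$ on $v_s$ and $(-1)^n$ on $v_{s+N}$. Hence all consecutive brackets of length $N$ are equal, and they remain positive after mutation. A window of length at most $n$ meets at most one translate of the mutated pair. It remains to prove that
\[
q_k=[v_{i-k+1},\ldots,v_{i-1},v']\qquad\text{and}\qquad q'_k=[v_i,v_{i+2},\ldots,v_{i+k}]
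\]
are positive for $1\leq k\leq n$. We use the three-term Pl\"ucker relations, in which $B$ is a list of $k-1$ vectors:
\begin{align*}
[x,B,z]\,[B,y]-[x,B,y]\,[B,z]&=[x,B]\,[B,y,z],\\
[x,B,z]\,[y,B]-[y,B,z]\,[x,B]&=[x,y,B]\,[B,z].
\end{align*}

In the second relation take $x=v_i$, $y=v_{i+1}$, $B=(v_{i+2},\ldots,v_{i+k})$ and $z=v_{i+k+1}$. It shows that $q'_k>0$ implies $q'_{k+1}>0$. As $q'_1=\rk v_i>0$, all the $q'_k$ are positive.

In the first relation take $x=v_{i-k}$, $B=(v_{i-k+1},\ldots,v_{i-1})$, $y=v_i$ and $z=v'$. The right side equals $-[x,B][B,v_i,v_{i+1}]$, which is negative. So $q_{k+1}\geq0$ implies $q_k>0$. Now $v_{i-n},\ldots,v_{i-1}$ and $v'$ all lie in the hyperplane $\chi(v_i,-)=0$. Thus $q_N=0$, and we conclude by descending induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{slope}]
Let $E$ and $E'$ be constructible bundles. A member of a collection can be moved to the first place by mutations which leave it unchanged. So there are collections $\mathcal E$ and $\mathcal E'$ in the orbit of $(\OO,\ldots,\OO(n))$ which begin with $E$ and $E'$. Write $\mathcal E'=\tau\mathcal E$ for a braid $\tau$.

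By Dehornoy's theorem \cite{Deh}, every braid is represented by a word in the $\sigma_i^{\pm1}$ which does not contain both $\sigma_1$ and $\sigma_1^{-1}$. After exchanging $E$ and $E'$ if necessary, we may assume that the word for $\tau$ does not contain $\sigma_1^{-1}$.

The letters $\sigma_i^{\pm1}$ with $i\geq2$ leave the first object unchanged. The letter $\sigma_1$ moves the first object to the second place. By Proposition \ref{positive}, the new first object has strictly smaller slope. So if $\mu(E)=\mu(E')$, the letter $\sigma_1$ does not occur, and $E\simeq E'$.
\end{proof}

By Theorem \ref{main}, an exceptional object is constructible as soon as its class is, up to sign, the class of a constructible bundle. Constructibility can thus be tested in the Grothendieck group.

Our arguments compare exceptional objects with one another and give no control of arbitrary subsheaves. They therefore do not reach the remaining part of the theorem of Dr\'ezet and Le Potier.

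\begin{quest}
Is every exceptional bundle on $\PP^n$ slope stable for $n\geq4$?
\end{quest}

\begin{thebibliography}{DLP85}

\bibitem[BDL23]{BDL}
A.~Bapat, A.~Deopurkar and A.~Licata.
\newblock Spherical objects and stability conditions on 2-CY quiver categories.
\newblock {\em Math. Z.}, 303, 2023.

\bibitem[Bei78]{Bei}
A.~Beilinson.
\newblock Coherent sheaves on $\PP^n$ and problems of linear algebra.
\newblock {\em Funct. Anal. Appl.}, 12:214--216, 1978.

\bibitem[BP94]{BP}
A.~Bondal and A.~Polishchuk.
\newblock Homological properties of associative algebras: the method of helices.
\newblock {\em Russian Acad. Sci. Izv. Math.}, 42:219--260, 1994.

\bibitem[Bri05]{Bri}
T.~Bridgeland.
\newblock t-structures on some local Calabi--Yau varieties.
\newblock {\em J. Algebra}, 289:453--483, 2005.

\bibitem[BT14]{BT}
C.~Brav and H.~Thomas.
\newblock Thin monodromy in $\mathrm{Sp}(4)$.
\newblock {\em Compos. Math.}, 150:333--343, 2014.

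\bibitem[CHS22]{CHS}
I.~Coskun, J.~Huizenga and G.~Smith.
\newblock Stability and cohomology of kernel bundles on projective space.
\newblock Preprint, 2022.

\bibitem[Deh94]{Deh}
P.~Dehornoy.
\newblock Braid groups and left distributive operations.
\newblock {\em Trans. Amer. Math. Soc.}, 345:115--150, 1994.

\bibitem[DLP85]{DLP}
J.-M.~Dr\'ezet and J.~Le~Potier.
\newblock Fibr\'es stables et fibr\'es exceptionnels sur $\PP_2$.
\newblock {\em Ann. Sci. \'Ecole Norm. Sup.}, 18:193--243, 1985.

\bibitem[GR87]{GR}
A.~Gorodentsev and A.~Rudakov.
\newblock Exceptional vector bundles on projective spaces.
\newblock {\em Duke Math. J.}, 54:115--130, 1987.

\bibitem[IU05]{IU}
A.~Ishii and H.~Uehara.
\newblock Autoequivalences of derived categories on the minimal resolutions of $A_n$-singularities on surfaces.
\newblock {\em J. Differential Geom.}, 71:385--435, 2005.

\bibitem[KO95]{KO}
S.~Kuleshov and D.~Orlov.
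\newblock Exceptional sheaves on del Pezzo surfaces.
\newblock {\em Russian Acad. Sci. Izv. Math.}, 44:479--513, 1995.

\bibitem[Pol11a]{Pol1}
A.~Polishchuk.
\newblock $K$-theoretic exceptional collections at roots of unity.
\newblock {\em J. K-Theory}, 7:169--201, 2011.

\bibitem[Pol11b]{Pol2}
A.~Polishchuk.
\newblock Simple helices on Fano threefolds.
\newblock {\em Canad. Math. Bull.}, 54:520--526, 2011.

\bibitem[Rud90]{Rud}
A.~Rudakov et al.
\newblock {\em Helices and vector bundles: Seminaire Rudakov}.
\newblock London Math. Soc. Lecture Note Ser. 148, Cambridge University Press, 1990.

\bibitem[ST01]{ST}
P.~Seidel and R.~Thomas.
\newblock Braid group actions on derived categories of coherent sheaves.
\newblock {\em Duke Math. J.}, 108:37--108, 2001.

\bibitem[Zub90]{Zub}
D.~Zube.
\newblock The stability of exceptional bundles on three dimensional projective space.
\newblock In \cite{Rud}.

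\end{thebibliography}

\end{document}
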